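\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper, margin=1in]{geometry}
\allowdisplaybreaks
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\Op}{\operatorname{Op}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\begin{abstract}
Let $H$ be an elliptic operator of order $2m$ on $\R^n$, $n\ge2$, all of whose coefficients, including the leading ones, are short range perturbations of those of $(-\Delta)^m$. If $H$ is non-trapping, then away from zero energy its wave operators are bounded on $L^p$, $1<p<\infty$, with a loss of $(n-1)|\frac12-\frac1p|$ derivatives. For $p\neq2$ they are bounded without loss if and only if the principal symbol of $H$ comes from a flat metric. For powers of the Laplacian of a non-trapping metric the bound holds at all energies, and the loss is optimal for every metric that is not flat.
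\end{abstract}

\title[Wave operators with variable coefficients]{Sharp $L^p$ bounds and rigidity for the wave operators of elliptic operators with variable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $H_0=(-\Delta)^m$ on $L^2(\R^n)$, where $m\ge1$ and $n\ge2$. We call a symmetric differential operator
$$
H=H_0+\sum_{|\alpha|\le 2m}a_\alpha(x)D^\alpha,\qquad |\partial^\gamma a_\alpha(x)|\les \la x\ra^{-\beta-|\gamma|}\ \text{ for all }\gamma,
$$
\emph{short range} if $\beta>1$ and its principal symbol satisfies $h(x,\xi)\gtrsim|\xi|^{2m}$. Terms of top order are allowed, and nothing is assumed to be small. For such $H$ the wave operators
$$
W_\pm=s\text{\,--}\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}
$$
exist and are complete, \cite[Ch.~XXX]{Hor}, so that
\begin{equation}\label{eq:inter}
f(H)P_{ac}(H)=W_\pm f(H_0)W_\pm^*.
\end{equation}
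When $H-H_0$ is a suitable potential the wave operators are bounded on $L^p$, and \eqref{eq:inter} carries $L^p$ estimates for $H_0$ over to $H$. We determine what becomes of this principle when all of the coefficients vary.

The main example comes from a \emph{short range metric} $g$ on $\R^n$, one for which $g_{ij}-\delta_{ij}$ obeys the bounds imposed on $a_\alpha$. Its Laplacian, transferred to $L^2(dx)$, is $H_g=-(\det g)^{1/4}\Delta_g(\det g)^{-1/4}$, and $H_g^m$ is short range. The \emph{rays} of $H$ are the integral curves in $\{\xi\ne0\}$ of the Hamilton field of $h^{1/2m}$. We say that $H$ is \emph{non-trapping} if $|x(t)|\to\infty$ at both ends of every ray. We say that $H$ is \emph{flat} if $h=|\xi|_g^{2m}$ for a metric $g$ of zero curvature; this places no condition on the lower order terms. Write $L^p_s=\la D\ra^{-s}L^p(\R^n)$ and
$$
s_p=(n-1)\Big|\frac12-\frac1p\Big|.
$$

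\begin{theorem}\label{thm:metric}
Let $g$ be a non-trapping short range metric which is not flat, let $H=H_g^m$, and let $1<p<\infty$. Then $W_\pm$ is bounded from $L^p_s$ to $L^p$ if and only if $s\ge s_p$.
\end{theorem}

For a flat metric $W_\pm$ is just a change of variables. For general $H$, resonances at zero energy can restrict the range of $p$, as they do for potentials, and we do not study that effect. We remove it by fixing any smooth function $\widetilde\chi$ that vanishes near zero and equals one near infinity. No spectral assumption is then needed; in particular $H$ may have embedded eigenvalues.

\begin{theorem}\label{thm:upper}
If $H$ is short range and non-trapping, then $W_\pm\widetilde\chi(|D|)$ is bounded from $L^p_{s_p}$ to $L^p$ for all $1<p<\infty$.
\end{theorem}

\begin{theorem}\label{thm:rigid}
Let $H$ be short range, with or without trapping.

{\rm(i)} If $H$ is flat, then $W_\pm\widetilde\chi(|D|)$ is bounded on $L^p$ for all $1<p<\infty$. If $H$ is not flat, it is unbounded on $L^p$ for every $p\in[1,\infty]$ other than $p=2$.

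{\rm(ii)} Suppose that $H$ is not flat, $1<p<\infty$, and $W_\pm\widetilde\chi(|D|)$ is bounded from $L^p_s$ to $L^p$. Then $s\ge\frac n2|\frac12-\frac1p|$. Moreover $s\ge s_p$ if $n\le3$, or if $H$ is non-trapping and some ray has different incoming and outgoing directions.
\end{theorem}

For equations of order four and higher the free evolution gains more derivatives than the wave operators lose. We therefore recover the free long time decay with no loss at all.

\begin{corollary}\label{cor:disp}
Let $g$ be a non-trapping short range metric and $2\le p<\infty$. Then
\begin{align*}
\|e^{-itH_g}P_{ac}f\|_p&\les|t|^{-n(\frac12-\frac1p)}\|f\|_{L^{p'}_{2s_p}}, &&t\ne0,\\
\|e^{-itH_g^m}P_{ac}f\|_p&\les|t|^{-\frac nm(\frac12-\frac1p)}\|f\|_{p'}, &&|t|\ge1,\quad m\ge2.
\end{align*}
\end{corollary}

The $L^p$ theory for $-\Delta+V$ goes back to Yajima \cite{Yaj}; see \cite{BS,CMY} for later developments. Goldberg and Green \cite{GG} gave the first higher order result, for $\Delta^2+V$ on $\R^3$. Other orders and dimensions, and threshold resonances, were then treated in \cite{EG,GY,MWY,CSWY1,CSWY2}. Rough potentials \cite{EGG} and, in one dimension, long range potentials \cite{HT} can destroy boundedness. In all of these works the leading coefficients are constant, and we are not aware of an earlier global $L^p$ bound when they are not.

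On the geometric side, Ito and Nakamura \cite{IN} showed for non-trapping second order operators that $W_\pm$ is locally a Fourier integral operator. The number $s_p$ is the loss in the local theorem of Seeger, Sogge and Stein \cite{SSS}. These facts do not give a global bound, because a deflected ray ends up arbitrarily far from the free one. Conjugate points are known to obstruct the $L^1\to L^\infty$ estimate for the Schr\"odinger equation, \cite{HW}, and Jia and Zhang \cite{JZ} quantify the effect of focusing on dispersive estimates on asymptotically conic manifolds. Metrics without conjugate points are flat if they are Euclidean outside a compact set, \cite{Cr}, or have a classical expansion at infinity with decay of order greater than two, \cite{GMT}. For Theorem~\ref{thm:metric} we need a related fact for every $\beta>1$: a metric that scatters no ray is flat (Proposition~\ref{prop:lens}).

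Our proof of the upper bound sorts the free rays by their distance $B$ from the origin. Up to harmless terms, the part of $W_-$ that belongs to a dyadic $B$ is
$$
\frac1B\int_\R e^{-it|D|}K(t)e^{it|D|}\,dt,
$$
where the $K(t)$ are Fourier integral operators which live in a ball of radius about $B$ and are controlled uniformly for all time. They are constructed in the interaction picture, an idea we take from Nakamura \cite{Nak,IN}. Conjugation by the half-wave group moves $K(t)$ to the shell $|x|\approx|t|$, and in polar coordinates it is again a Fourier integral operator with bounds independent of $t$. The shells have bounded overlap, and the short range condition makes the sum over $B$ converge.

Section~\ref{sec:prelim} fixes notation and lists the standard tools. Sections~\ref{sec:high} and \ref{sec:low} contain the upper bounds away from and near zero energy. Section~\ref{sec:rigid} contains the lower bounds and completes the proofs of the theorems. Two propositions, one on propagation and one geometric, are proved in Sections~\ref{sec:prop} and \ref{sec:lens}.

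\section{Preliminaries}\label{sec:prelim}

Complex conjugation exchanges the two wave operators and replaces $H$ by a short range operator with the same principal symbol. So we consider only $W=W_-$.

We write $\omega=\xi/|\xi|$, and fix a smooth $\varphi$ with $0\le\varphi\le1$, supported in $[-2,2]$ and equal to one on $[-1,1]$. The class $\Sigma^l$ consists of functions with $|\partial^\gamma a(x)|\les\la x\ra^{l-|\gamma|}$. The class $\Psi^{k,l}$ consists of pseudodifferential operators whose symbols obey $|\partial_x^\alpha\partial_\xi^\gamma a|\les\la x\ra^{l-|\alpha|}\la\xi\ra^{k-|\gamma|}$. For $B\ge1$, the symbol class $S^k_B$ is defined by $|\partial_x^\alpha\partial_\xi^\gamma a|\les B^{-|\alpha|}\la\xi\ra^{k-|\gamma|}$, and $S^k=S^k_1$. Membership in a class is always meant uniformly in all parameters.

We write $R=O_\cS(c)$ if $R$ has a kernel in the Schwartz class $\cS(\R^{2n})$ with every seminorm $\les c$. A family of operators $T$ is \emph{$O(c)$ on $\cS$} if $c^{-1}T$ is equicontinuous on $\cS(\R^n)$. An exponent $-\infty$ means that every negative power is allowed.

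Let $e_N(t,x)=\la x\ra^{-\frac{n-1}2}\la|x|-|t|\ra^{-N}$. We say that a family $A(t)$ \emph{radiates} if, for each $N$, $|A(t)f(x)|$ is at most $e_N(t,x)$ times a Schwartz seminorm of $f$.

\begin{lemma}\label{lem:adm}
For $N\geq n+1$ the kernel $\int_\R e_N(t,x)e_N(t,y)\,dt$ defines a bounded operator on $L^p$, $1\le p\le\infty$. If $A_1(t),A_2(t)$ radiate and $R(t)=O_\cS(1)$, then $\int_\R A_1(t)R(t)A_2(t)^*\,dt$ is bounded on these spaces.
\end{lemma}

\begin{proof}
The kernel is $\les(\la x\ra\la y\ra)^{-\frac{n-1}2}\la|x|-|y|\ra^{-N}$. Since $\la x\ra\les\la y\ra\la|x|-|y|\ra$, it passes the Schur test, as in \cite[Section~2]{GG}. Expanding the kernel of $R(t)$ in Hermite functions shows that the kernel of $A_1RA_2^*$ is $O(e_N(t,x)e_N(t,y))$.
\end{proof}

\subsection*{Fourier integral operators}
Let $0\le\eps\le1$. A family of operators on $\R^n$ or on $\R\times\mathbb S^{n-1}$ belongs to $I^k_\eps$ if, up to $O_\cS(1)$, it satisfies the following conditions. The kernels are supported in a fixed compact set. They are Fourier integral operators of order $k$, given by boundedly many oscillatory integrals with uniformly non-degenerate phases and uniform bounds on the phases and amplitudes. They are associated with homogeneous canonical transformations $\kappa$ such that $\kappa^{\pm1}=\mathrm{id}+O(\eps)$ in $C^\infty$ on $|\xi|=1$. Thus $I^k_1$ just means a bounded family, and $I^k_0$ consists of pseudodifferential operators.

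We use four known facts. The constants in the first three depend only on the bounds just described.

\smallskip
(F1) \cite[Ch.~XXV]{Hor} The classes $I^k_1$ are stable under adjoints, under composition, and under composition with $\Op S^l$. Orders add and canonical transformations compose. If $\kappa$ has a generating function $\phi(z,\zeta)$, then modulo smoothing operators the operator is $f\mapsto\int e^{i\phi}a(z,\zeta)\widehat f(\zeta)\,d\zeta$ with $a\in S^k$.

(F2) \cite[Ch.~VIII]{Tay} Let $L(\tau)$ have symbol $w_\tau+r_\tau$, where $w_\tau\in\la\tau\ra^{-\beta}S^1$ is real and homogeneous for $|\xi|\ge1$, and $r_\tau\in\la\tau\ra^{-\beta}S^0$. Suppose $L(\tau)=L(\tau)\chi$ for a fixed $\chi\in C_c^\infty$, and let $C\in I^0_0$. Then the solution of $K'=-iLK$, $K(-\infty)=C$, belongs to $I^0_1$. It is associated with the Hamilton flow of $w$ from $-\infty$ to $\tau$, which transports the microsupport and the elliptic set of $C$. (Because $\la\tau\ra^{-\beta}$ is integrable, a change of time variable turns this into the usual statement on a bounded interval.)

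(F3) \cite{SSS} Operators in $I_1^{-s_p}$ are bounded on $L^p$, $1<p<\infty$.

(F4) \cite{Ruz} Let an elliptic Fourier integral operator of order $-s$ be associated with $(y,\eta)\mapsto(x,\xi)$, and let $k$ be the maximal rank of $\partial_\eta x$. If the operator maps $L^p_{comp}$ to $L^p_{loc}$, $1<p<\infty$, then $s\ge k|\frac12-\frac1p|$.
\smallskip

When $\kappa$ is $\eps$-close to the identity, the loss in (F3) begins only at frequency $1/\eps$.

\begin{lemma}\label{lem:sss}
Let $1<p<\infty$ and $s=s_p$. If $T\in I^0_\eps$ and $\eps^sT\in I^{-s}_\eps$, then $T$ is bounded on $L^p$ uniformly in $\eps$.
\end{lemma}

\begin{proof}
By (F3) we may assume that $\eps$ is small. In local coordinates $T$ then has phase $z\cdot\zeta+\eps\phi_1(z,\zeta)$, with $\phi_1$ homogeneous and bounded in $S^1$. Its amplitude may be taken to be supported in $|\zeta|\ge1$, and the two hypotheses give $|\partial_z^\alpha\partial_\zeta^\gamma a|\les\la\eps\zeta\ra^{-s}|\zeta|^{-|\gamma|}$. Now $e^{i\eps\phi_1}a\,\varphi(\eps|\zeta|)\in S^0$, so this part of $T$ is a bounded pseudodifferential operator.

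In the remaining part put $z=\eps z'$ and $\zeta=\zeta'/\eps$. The phase becomes $z'\cdot\zeta'+\phi_1(\eps z',\zeta')$, and the amplitude lies in $S^{-s}$. Integration by parts shows that the kernel decays rapidly outside a fixed neighborhood of the diagonal. So it is enough to bound the operator on unit cubes, where (F3) applies.
\end{proof}

\subsection*{Reduction to first order}
Choose $0<\delta<10^{-2}$ so that $\widetilde\chi=0$ on $[0,9\delta]$. For $0\le j\le3$ let $\psi_j$ be smooth and non-decreasing, equal to zero below $(2j+2)\delta$ and to one above $(2j+3)\delta$. As an operator, $\psi_j$ means $\psi_j(|D|)$. Let $F$ be smooth, positive and non-decreasing, constant on $(-\infty,0]$, with $F(\lambda^{2m})=\lambda$ for $\lambda\ge\delta$. Put
$$
Q=F(H),\qquad Q_0=F(H_0)=q_0(D),\qquad V=Q-Q_0,\qquad q=h^{\frac1{2m}},\qquad v=q-|\xi|,
$$
$$
U(t)=e^{-itQ},\qquad U_0(t)=e^{-itQ_0},\qquad E(t)=\psi_0U_0(t)=\psi_0e^{-it|D|}.
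$$
By stationary phase, $E(t)$ radiates.

If $f$ is a symbol of order $k$ on $\R$, then $f(H)\in\Psi^{2mk,0}$. Its symbol has an expansion $f(\sigma)+\sum_jf^{(j)}(\sigma)d_j$, where $\sigma$ is the Weyl symbol of $H$ and the $d_j$ are built from products of derivatives of $\sigma$, each product containing an $x$ derivative; see \cite{Bony,HV} and \cite[Ch.~8]{DS}. It follows that
\begin{equation}\label{eq:calc}
\begin{gathered}
V\in\Psi^{1,-\beta},\qquad V-\Op(\psi_0v)\in\Psi^{0,-\beta},\qquad \psi_j(Q)-\psi_j\in\Psi^{-\infty,-\beta},\\
\psi_{j+1}(Q)A(1-\psi_j)=O_\cS(1)\quad\text{for every }A\in\Psi^{k,l}.
\end{gathered}
\end{equation}
The groups $U(t)$ and $U_0(t)$ are uniformly bounded on each Sobolev space $H^l$, and they act on $\cS$ with polynomial growth in each seminorm.

Let $\widehat u\in C_c^\infty(\R^n\setminus0)$ and let $f$ be real and smooth with $f'>0$ on the spectral support of $u$. For $t<0$, non-stationary phase gives
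$$
\|(W-1)e^{-itf(H_0)}u\|_2\le\int_{-\infty}^0\|(H-H_0)e^{-isH_0-itf(H_0)}u\|_2\,ds\les\la t\ra^{1-\beta}.
$$
Hence $Wu=\lim_{t\to-\infty}e^{itf(H)}e^{-itf(H_0)}u$. This is the invariance principle. It shows that $W\psi_0=\lim_{t\to-\infty} U(-t)U_0(t)\psi_0$, and that the wave operators of $H_g^m$ do not depend on $m$.

\subsection*{Classical scattering}
Let $\Phi^t$ be the Hamilton flow of $q$ and let $\Phi_0^t(x,\xi)=(x+t\omega,\xi)$. Then $\Phi_0^{-t}\Phi^{t-s}\Phi_0^s$ is the flow from time $s$ to time $t$ of the Hamiltonian $v(x+t\omega,\xi)$. On compact sets this Hamiltonian is $O(\la t\ra^{-\beta})$ with all derivatives. Therefore the homogeneous canonical maps
$$
\Omega_\pm=\lim_{t\to\pm\infty}\Phi^{-t}\Phi_0^t,\qquad \kappa_t=\Phi_0^{-t}\Phi^t\Omega_-
$$
are defined on all of $T^*\R^n\setminus0$, and $\kappa_t$ is the flow from $-\infty$ to $t$. We have $q\circ\Omega_\pm(y,\eta)=|\eta|$ and $\Phi^t\Omega_\pm=\Omega_\pm\Phi_0^t$. If space and time are rescaled by $|y|$, the Hamiltonian becomes $O(|y|^{-\beta}\la\tau\ra^{-\beta})$ along half-lines that stay away from the origin. This shows that, with all $\eta$ derivatives,
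\begin{equation}\label{eq:Omega}
\Omega_\pm(y,\eta)-(y,\eta)\in\Sigma^{1-\beta}\times\Sigma^{-\beta}\qquad\text{where }|\eta|=1,\ \pm y\cdot\eta\ge-\tfrac12|y|.
\end{equation}

Suppose now that $H$ is non-trapping. We have $\{q,x\cdot\omega\}=1+O(\la x\ra^{-\beta})$. Following \cite{GM}, set
\begin{equation}\label{eq:escape}
a(x,\xi)=x\cdot\omega-C\varphi(|x|/R_2)\int_0^\infty\varphi(|x(t)|/R_1)\,dt,
\end{equation}
where $x(t)$ is the ray issued from $(x,\xi)$. The integral is smooth and bounded. Choosing $R_1$, then $C$, then $R_2$ large gives $\{q,a\}\ge\frac12$. So rays escape at a linear rate, the maps $\Omega_\pm$ are onto, and as $t\to+\infty$ the map $\kappa_t$ converges locally in $C^\infty$ to the \emph{scattering map} $S=\Omega_+^{-1}\Omega_-$. This map commutes with $\Phi_0^t$, and by \eqref{eq:Omega},
\begin{equation}\label{eq:Sinf}
S(y,\eta)-(y,\eta)\to0\qquad\text{as }|y|\to\infty\text{ with }y\perp\eta,\ |\eta|=1.
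\end{equation}

\section{High Energy}\label{sec:high}

Since $\widetilde\chi=\psi_3^2\widetilde\chi$, Theorem~\ref{thm:upper} is contained in the following statement.

\begin{prop}\label{prop:high}
Let $H$ be short range and non-trapping, and $1<p<\infty$. Then $W\psi_3^2$ is bounded from $L^p_{s_p}$ to $L^p$. If $h=|\xi|^{2m}$, it is bounded on $L^p$.
\end{prop}

Let $P$ be the projection orthogonal to the eigenfunctions of $H$, and define
$$
V(t)=U_0(-t)\psi_1V\psi_1U_0(t),\qquad M(t)=\psi_2(Q)U(-t)U_0(t)\psi_0,\qquad\Theta=P\psi_2(Q).
$$
Then $M(-\infty)=W\psi_2$ and
\begin{equation}\label{eq:M}
M'(t)=iM(t)V(t)+iU(-t)R_0E(t),\qquad R_0=\psi_2(Q)(V-\psi_1V\psi_1).
\end{equation}
By \eqref{eq:calc}, $R_0$ has a Schwartz kernel, so $R_0E(t)$ is $O(\la t\ra^{-\infty})$ on $\cS$. The next result controls all of our error terms. It is proved in Section~\ref{sec:prop}.

\begin{prop}\label{prop:prop}
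{\rm(i)} For every short range $H$, $V(t)$ is $O(\la t\ra^{-\beta})$ on $\cS$ and $M(t)$ is $O(1)$ on $\cS$.

{\rm(ii)} If $H$ is non-trapping, then $\Theta\in\Psi^{0,0}$, the family $U_0(-t)U(t)\Theta$ is $O(1)$ on $\cS$, the family $U(t)\Theta$ radiates, and
\begin{equation}\label{eq:locdec}
\|\la x\ra^{-N}U(t)\Theta f\|_{H^l}\les\la t\ra^{1-N}\|\la x\ra^Nf\|_{H^{l+2}},\qquad N,l\in\mathbb N.
\end{equation}

{\rm(iii)} If the coefficients $a_\alpha$ tend to zero in $\Sigma^{-\beta}$, then eventually $H$ is non-trapping and $\Theta=\psi_2(Q)$. All of these bounds are then uniform, as is the Kato smoothness of $\la x\ra^{-\beta/2}$ with respect to $Q$ on compact subsets of $[4\delta,\infty)$.
\end{prop}

The main terms are handled by the following lemma, which turns local estimates into global ones.

\begin{lemma}\label{lem:transport}
Let $K(t)$, $t\in\R$, be a measurable family in $I^0_\eps$, and let $\cI[K]=\int_\R E(t)K(t)E(t)^*\,dt$. Then for $1<p<\infty$ and $f\in\cS$, uniformly in $0\le\eps\le1$,
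$$
\|\cI[K]f\|_p\les\|\la\eps D\ra^{s_p}f\|_p.
$$
\end{lemma}

\begin{proof}
Put $s=s_p$ and $K_1(t)=K(t)\la\eps D\ra^{-s}$. Then $K_1\in I^0_\eps$ and $\eps^sK_1\in I^{-s}_\eps$, and we must show that $\cI[K_1]$ is bounded on $L^p$. By Lemma~\ref{lem:adm} we may assume that $K_1=\chi K_1\chi$, with $\chi$ smooth and supported in $|y|\le R$.

Fix $t_0\gg R$ and let $|t|\ge t_0$. For $|x-y|\ge1$ the kernel of $E(t)$ is
$$
\sum_\pm\int_0^\infty e^{i\lambda(\pm|x-y|-t)}\psi_0(\lambda)\lambda^{n-1}A_\pm(\lambda|x-y|)\,d\lambda,
$$
where $A_\pm$ are symbols of order $-\frac{n-1}2$. Let $\zeta\in C_c^\infty(\R)$ equal one on $[-R-1,R+1]$. Write $E(t)\chi=E_0(t)+E_1(t)$, where $E_0(t)$ is the term whose sign is that of $t$, multiplied by $\zeta(|x|-|t|)\chi(y)$. The phase is non-stationary in everything else, so $|\partial_y^\alpha E_1(t;x,y)|\les e_N(t,x)$ for all $\alpha$ and $N$. Recall that $E(t)$ radiates, and that $K_1$ and $K_1^*$ are $O(1)$ on $\cS$. Hence
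$$
EK_1E^*-E_0K_1E_0^*=E_1K_1E^*+EK_1E_1^*-E_1K_1E_1^*
$$
has kernel $O(e_N(t,x)e_N(t,y))$, and Lemma~\ref{lem:adm} bounds its integral.

Now use coordinates $x=(|t|+\sigma)\theta$, where $(\sigma,\theta)\in\operatorname{supp}\zeta\times\mathbb S^{n-1}$. Set $J_tu(x)=|t|^{-\frac{n-1}2}u(\sigma,\theta)$. Then $E_0(t)=J_tG_t$, where $G_t$ has kernel
$$
\int_0^\infty e^{\pm i\lambda d_t}\,b_t(\sigma,\theta,y,\lambda)\,d\lambda,\qquad d_t=\big|(|t|+\sigma)\theta-y\big|-|t|,
$$
and $b_t$ is bounded among symbols of order $\frac{n-1}2$. We have $d_t=\sigma-\theta\cdot y+O(|t|^{-1})$ in $C^\infty$. The limiting phase is that of the Radon transform, and for $\lambda>0$ it parametrizes the graph of a canonical transformation. So the $G_t$ are a bounded family of Fourier integral operators of order zero from $\R^n$ to the cylinder. Their canonical transformations $\gamma_t$, which are $\Phi_0^t$ written in the new coordinates, are bounded in $C^\infty$ together with their inverses.

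If $\kappa=\mathrm{id}+O(\eps)$, then $\gamma_t\kappa\gamma_t^{-1}=\mathrm{id}+O(\eps)$. By (F1) and Lemma~\ref{lem:sss}, the operators $G_tK_1(t)G_t^*$ are uniformly bounded on $L^p$ of the cylinder. The $L^p$ operator norms of $J_t$ and $J_t^*$ are comparable to $|t|^{(n-1)(\frac1p-\frac12)}$ and to its reciprocal. Consequently $T(t)=E_0(t)K_1(t)E_0(t)^*$ is bounded on $L^p(\R^n)$ uniformly in $t$.

For $|t|\le t_0$ we get the same conclusions by letting $E_0(t)$ be $E(t)\chi$ cut off to a large ball. In both cases the kernel of $T(t)$ is supported in $Y_t\times Y_t$, where $Y_t=\{x:||x|-|t||\le C\}$. Each $x$ lies in $Y_t$ for a set of times of bounded measure. By H\"older's inequality,
$$
\Big\|\int T(t)f\,dt\Big\|_p^p\les\int\|T(t)f\|_p^p\,dt\les\int\|f\|_{L^p(Y_t)}^p\,dt\les\|f\|_p^p.
$$
\end{proof}

We now split phase space according to the impact parameter $b=|x-(x\cdot\omega)\omega|$. Let $\varphi_1=\varphi$, and let $\varphi_B(b)=\varphi(b/B)-\varphi(2b/B)$ for $B=2,4,8,\dots$. Take $\varphi_0\in C_c^\infty(-1,1)$ with integral one, and define
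$$
C_B=\psi_1\Op^w\big(|\xi|\psi_3(|\xi|)\varphi_0(x\cdot\omega/B)\varphi_B(b)\big)\psi_3|D|^{-1},\qquad
\Pi_B=\frac1B\int_\R U_0(t)C_BU_0(-t)\,dt.
$$
Since $\delta(|\xi|-|\eta|)=|\eta|\,\delta(\frac12|\xi|^2-\frac12|\eta|^2)$, we also have $\Pi_B=B^{-1}\int e^{it\Delta/2}C_B|D|e^{-it\Delta/2}\,dt$. This last conjugation replaces $x$ by $x-t\xi$ in a Weyl symbol, with no error. Hence $\Pi_B=\psi_1\Op^w(\psi_3\varphi_B)\psi_3$, and by dominated convergence
\begin{equation}\label{eq:partition}
\sum_B\la\Pi_Bf,u\ra=\la\psi_3^2f,u\ra,\qquad f,u\in\cS.
\end{equation}
As $\Pi_B$ commutes with $U_0(t)$, we have $\psi_2\Pi_B=\Pi_B\psi_2=\Pi_B$.

For fixed $B$, let $T^\flat$ denote the operator $T$ written in the variable $x/B$. The symbol $a(x,\xi)$ becomes $a(Bx,\xi/B)$, so $S^0_B$ is mapped into $S^0$. In particular $C_B^\flat\in I^0_0$. Its microsupport lies in the set $\Gamma$ where $|x\cdot\omega|\le1$ and $\frac12\le b\le2$; for $B=1$ the lower bound on $b$ is dropped.

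We choose a cut-off $\chi(x,\omega)$ and put
$$
w_\tau(x,\xi)=\chi(x,\omega)\,v\big(B(x+\tau\omega),\xi\big).
$$
For $B\ge B_0$, let $\chi$ be supported in $\{|x|\le5,\ b\ge\frac14\}$ and equal to one on $\{|x|\le4,\ b\ge\frac13\}$. On its support $|x+\tau\omega|\gtrsim\la\tau\ra$. For $B<B_0$, let $\chi=\chi(x)\in C_c^\infty$ equal one on a large ball. In both cases, after a cut-off near $\xi=0$,
\begin{equation}\label{eq:w}
w_\tau\in B^{-\beta}\la\tau\ra^{-\beta}S^1.
\end{equation}
We arrange that \emph{for all time the flow of $w$ keeps $\Gamma$ a fixed distance inside $\{\chi=1\}$}. For $B\ge B_0$ this follows from \eqref{eq:w} once $B_0$ is large. For the finitely many other $B$ it holds if the ball is large enough, because the non-trapping condition makes $\kappa_t$ locally bounded uniformly in $t$.

Let $Z$ be the operator with kernel $(2\pi)^{-n}\int e^{i(x-y)\cdot\xi}\chi(y/B,\omega)\psi_0(|\xi|)\,d\xi$, and write $\rho=B+|t|$.

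\begin{lemma}\label{lem:egorov}
The operator $L(\tau)=B\big(V(B\tau)Z\big)^\flat$ has symbol $w_\tau+r_\tau$, where $r_\tau\in B^{1-\beta}\la\tau\ra^{-\beta}S^0$. If $R$ has a Schwartz kernel, then $RU_0(t)Z=O_\cS(\rho^{-\infty})$.
\end{lemma}

\begin{proof}
There are $c,\rho_0>0$ such that $|y+t\omega|\ge4c\rho$ whenever $\chi(y/B,\omega)\ne0$ and $\rho\ge\rho_0$. Put $\zeta(x)=\varphi(|x|/c\rho)$ if $\rho\ge\rho_0$, and $\zeta=0$ otherwise. In the kernel of $\zeta U_0(t)Z$ the phase has $\xi$ gradient $x-y-t\omega$, which is of size $\rho$. Each integration by parts gains $(\rho|\xi|)^{-1}$, so
$$
\zeta U_0(t)Z=O_\cS(\rho^{-\infty}).
$$
Since $R(1-\zeta)=O_\cS(\rho^{-\infty})$, the second claim follows. We also obtain
$$
V(t)Z=U_0(-t)\Op(a)U_0(t)Z+O_\cS(\rho^{-\infty}),\qquad\Op(a)=\psi_1V\psi_1(1-\zeta).
$$
By \eqref{eq:calc}, $a\in\rho^{-\beta}S^1_\rho$ and $a-(1-\zeta)\psi_0v\in\rho^{-\beta}S^0_\rho$.

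The symbol of $U_0(-t)\Op(a)U_0(t)$ is the oscillatory integral
$$
a_t(x,\xi)=(2\pi)^{-n}\iint e^{-iy\cdot\eta}a\big(x+y+t\nu(\xi,\eta),\xi\big)\,dy\,d\eta,\qquad\nu=\int_0^1\nabla q_0(\xi+s\eta)\,ds.
$$
A derivative of $\nu$ of order $j$ is $O((\la\eta\ra/\la\xi\ra)^{i})$ for each $0\le i\le j$. Each factor $t$ produced by the chain rule comes with an $x$ derivative of $a$, and $|t|\le\rho$. Powers of $\la\eta\ra$ are removed by integrating by parts in $y$. Thus $a_t\in\rho^{-\beta}S^1_\rho$, and Taylor's formula at $\eta=0$ gives $a_t-a(x+t\nabla q_0(\xi),\xi)\in\rho^{-\beta}S^0_\rho$.

Compose with $Z\in\Op S^0_B$, using $S^k_\rho\subset S^k_B$ and the fact that $\zeta(x+t\omega)\chi(x/B,\omega)=0$. We find that the symbol of $V(t)Z$ is $\psi_0^2\,\chi(x/B,\omega)v(x+t\omega,\xi)$ modulo $\rho^{-\beta}S^0_B$. So the symbol of $L(\tau)$ is $\psi_0^2(|\xi|/B)w_\tau$ modulo $B^{1-\beta}\la\tau\ra^{-\beta}S^0$. Finally $(1-\psi_0^2(|\xi|/B))w_\tau$ lies in this last class by \eqref{eq:w}, since it is supported in $|\xi|\les B$.
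\end{proof}

Define $K(t)$ by
$$
K'(t)=-iV(t)ZK(t),\qquad K(-\infty)=C_B,
$$
and let $K_B(\tau)=K(B\tau)^\flat$, so that $K_B'=-iLK_B$. By (F2), \eqref{eq:w} and Lemma~\ref{lem:egorov}, $K_B\in I^0_\eps$ with $\eps=B^{-\beta}$. If $v=0$ we may take $\eps=0$. The cut-offs in $V(t)$ and $C_B$ give $K=\psi_0K=K\psi_2$.

\begin{lemma}\label{lem:error}
We have $M(t)K(t)=W\psi_2C_B+R(t)$, where $R(t)=R(t)\psi_0=O_\cS(B^{-\infty})$ uniformly in $t\in\R$.
\end{lemma}

\begin{proof}
Write $Z=\psi_0Z_0$, where $Z_0^\flat$ has amplitude $\chi(y,\omega)$, cut off near $\xi=0$. Because the flow keeps $\Gamma$ inside $\{\chi=1\}$, we have $(1-Z_0^\flat)K_B=O_\cS(1)$. This operator is unchanged by a factor $\psi_2(|D|/B)$ on the right, so it is in fact $O_\cS(B^{-\infty})$. Undoing the dilation costs a power of $B$ in each seminorm. Therefore $(1-Z)K=\psi_0(1-Z_0)K=O_\cS(B^{-\infty})$.

By \eqref{eq:M},
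$$
(MK)'=iM(t)V(t)(1-Z)K+iU(-t)R_0E(t)(1-Z)K+iU(-t)R_0\psi_0U_0(t)ZK.
$$
The first term is $O_\cS(B^{-\infty}\la t\ra^{-\beta})$ by Proposition~\ref{prop:prop}(i). The second is $O_\cS(\rho^{-\infty})$ by the remark after \eqref{eq:M}, and so is the third by Lemma~\ref{lem:egorov}. Now integrate from $-\infty$ to $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
We may assume $p\ne2$, and we write $s=s_p$. Multiply the identity of Lemma~\ref{lem:error} by $U(t)\Theta$ on the left and by $U_0(-t)$ on the right, and integrate. Since $U(t)\Theta W=W\psi_2U_0(t)$, we get
\begin{equation}\label{eq:WPi}
W\Pi_B=\Theta\psi_2(Q)T_B-\frac1B\int_\R U(t)\Theta R(t)E(t)^*\,dt,\qquad T_B=\frac1B\int_\R U_0(t)K(t)U_0(-t)\,dt.
\end{equation}
By Proposition~\ref{prop:prop}(ii) and Lemma~\ref{lem:adm}, the term containing $R(t)$ has norm $O(B^{-\infty})$ on $L^p$. The operator $\Theta\psi_2(Q)\in\Psi^{0,0}$ is bounded on $L^p$.

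Let $\mu=B^{1-\beta}$. We have $T_B^\flat=\cI[K_B]$ and $\Pi_B^\flat=\cI[C_B^\flat]$. Lemma~\ref{lem:transport}, written in the original variables, gives
\begin{equation}\label{eq:b1}
\|(T_B-\Pi_B)f\|_p\les\|\la\mu D\ra^sf\|_p.
\end{equation}
Next, $K_B(\tau)-C_B^\flat=-i\int_{-\infty}^\tau L(\sigma)K_B(\sigma)\,d\sigma$. The symbol $\la\xi/B\ra^{-1}$ lies in both $S^0$ and $BS^{-1}$, so Lemma~\ref{lem:egorov} and \eqref{eq:w} show that
$$
L(\sigma)K_B(\sigma)\la D/B\ra^{-1}\in\mu\la\sigma\ra^{-\beta}I^0_\eps.
$$
For each $\sigma$, apply Lemma~\ref{lem:transport} to the family equal to this operator for $\tau>\sigma$ and to zero otherwise. Integrating in $\sigma$ gives
\begin{equation}\label{eq:b2}
\|(T_B-\Pi_B)f\|_p\les\mu\|\la\mu D\ra^s\la D\ra f\|_p.
\end{equation}
Use \eqref{eq:b2} for $\varphi(\mu^{1/2}|D|)f$ and \eqref{eq:b1} for the rest of $f$. By Mikhlin's theorem,
$$
\|(T_B-\Pi_B)f\|_p\les(\mu^{1/2}+\mu^{s/2})\|f\|_{L^p_s}.
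$$
This is summable over dyadic $B$, because $\beta>1$. If $v=0$, then $\eps=0$ and $L(\sigma)$ has order zero, so the proof of \eqref{eq:b2} gives the summable bound $\mu\|f\|_p$.

It remains to sum \eqref{eq:WPi}. For $u\in\cS$, the function $\psi_2W^*u$ is the weak limit of $\psi_0U_0(-t)U(t)\Theta u$ as $t\to-\infty$. It therefore lies in $\cS$, by Proposition~\ref{prop:prop}(ii). As $\la W\Pi_Bf,u\ra=\la\Pi_Bf,\psi_2W^*u\ra$, we may use \eqref{eq:partition} on both sides of \eqref{eq:WPi}. Up to an operator bounded on $L^p$, the result is
$$
W\psi_3^2=\Theta\psi_2(Q)\Big(\psi_3^2+\sum_B(T_B-\Pi_B)\Big).
$$
\end{proof}

\section{Low Energy}\label{sec:low}

For a metric, low energies can be reached by rescaling. Trapping plays no role here.

\begin{prop}\label{prop:low}
Let $g$ be a short range metric, $H=H_g$, $\theta\in C_c^\infty(\frac12,2)$ and $1<p<\infty$. There is $c_p>0$ such that $\|(W-1)\theta(|D|/\lambda)\|_{p\to p}\les\lambda^{c_p}$ for all small $\lambda>0$.
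\end{prop}

By scaling, we must estimate $(W^\lambda-1)\theta(|D|)$, where $W^\lambda$ is the wave operator of $g_\lambda(x)=g(x/\lambda)$. We compare $g_\lambda$ with
$$
g'=I+(1-\varphi(|x|))(g_\lambda-I).
$$
The two metrics agree for $|x|\ge2$, and $g'-I\in\lambda^\beta\Sigma^{-\beta}$. Let $F_1$ be smooth and non-decreasing, constant near $(-\infty,0]$ and near $+\infty$, with $F_1(k^2)=k$ for $\frac1{10}\le k\le10$. Put $A=F_1(H_{g_\lambda})$, $A'=F_1(H_{g'})$ and $T=A-A'$.

\begin{lemma}\label{lem:T}
There is $c>0$ such that $\|\la x\ra^NT\la x\ra^N\|_{2\to2}\les\lambda^c$ for every $N$.
\end{lemma}

\begin{proof}
Up to a constant, $F_1(k^2)$ is an even function in $C_c^\infty(\R)$. So $T$ is the integral of $\cos(tH_{g_\lambda}^{1/2})-\cos(tH_{g'}^{1/2})$ against a Schwartz function of $t$. By finite speed of propagation, this difference has its kernel in $|x|,|y|\les\la t\ra$. Hence all of the weighted norms are $O(1)$, and by interpolation it suffices to treat $N=0$. Since $F_1(H)$ is a smooth function of $(H+1)^{-1}$, it suffices to compare the resolvents at $-1$.

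Let $d=(\det g_\lambda)^{1/2}$ and $\mathbf a=d\,g_\lambda^{-1}$. Then $(H_{g_\lambda}+1)^{-1}=d^{1/2}Gd^{1/2}$ with $G=(-\operatorname{div}\mathbf a\nabla+d)^{-1}$. Using primes for $g'$, we have
$$
G-G'=G\big(\operatorname{div}(\mathbf a-\mathbf a')\nabla-(d-d')\big)G'.
$$
The maps $G:H^{-1}\to H^1$ and $G':L^2\to H^2$ are uniformly bounded. The functions $\mathbf a-\mathbf a'$, $d-d'$ and $d^{1/2}-d'^{1/2}$ are $O(\la x/\lambda\ra^{-\beta})$, so their $L^{n+1}$ norms are $O(\lambda^{n/(n+1)})$. By the Sobolev inequality the same bound holds for their norms as multipliers from $H^1$ to $L^2$. It therefore holds for the difference of the resolvents.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
Let $\theta_1\in C_c^\infty(\frac18,8)$ equal one on $[\frac14,4]$. Let $W'$ be the wave operator of $g'$, and let $W''$ be that of the pair $A,A'$. The invariance principle and the chain rule give
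\begin{equation}\label{eq:chain}
W^\lambda\theta(|D|)=W''\theta(A')\,W'\theta_1(|D|).
\end{equation}

By Proposition~\ref{prop:prop}(iii), the constants of Section~\ref{sec:high} are uniform for $H_{g'}$. Thus $W'\theta_1(|D|)$ is uniformly bounded on $L^p$. Cook's formula and Kato smoothness give $\|\theta_1(A')(W'-1)\theta(|D|)\|_{2\to2}\les\lambda^\beta$. Since $\theta_1(A')-\theta_1(|D|)=O(\lambda^\beta)$, we conclude that $\|(W'-1)\theta(|D|)\|_{2\to2}\les\lambda^\beta$. Also, $\mathcal E(t)=e^{-itA'}\theta_1(A')$ radiates, and $\theta_1(A')\in\Psi^{-\infty,0}$. So for large $N$,
\begin{equation}\label{eq:Eprime}
|\mathcal E(t)f(x)|\les e_{n+1}(t,x)\|\la x\ra^Nf\|_2,\qquad\|\la x\ra^{-N}\mathcal E(t)\la x\ra^{-N}\|_{2\to2}\les\la t\ra^{1-N}.
\end{equation}

For $k\in[\frac12,2]$ write
$$
\mathcal R(k)=(A'-k-i0)^{-1}=i\int_0^\infty e^{itk}\mathcal E(t)\,dt+\mathcal R_1(k),\qquad \mathcal R_1(k)=\frac{1-\theta_1(A')}{A'-k}\in\Psi^{0,0}.
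$$
By \eqref{eq:Eprime}, $\la x\ra^{-N}\mathcal R(k)\la x\ra^{-N}$ is bounded in $C^{N-3}$. By Lemma~\ref{lem:T} and a Neumann series, $\mathcal T(k)=T(1+\mathcal R(k)T)^{-1}$ exists and $\la x\ra^N\mathcal T(k)\la x\ra^N=O(\lambda^c)$ in $C^{N-3}$. Hence
$$
\theta(k)\mathcal T(k)=\int e^{isk}T_1(s)\,ds,\qquad\theta(k)\mathcal R_1(k)\mathcal T(k)=\int e^{isk}T_2(s)\,ds,
$$
with $\|\la x\ra^NT_j(s)\la x\ra^N\|_{2\to2}\les\lambda^c\la s\ra^{3-N}$. The stationary formula expresses $1-W''$ as the integral of $\mathcal R(k)\mathcal T(k)$ against the spectral measure of $A'$. In the present notation it reads
$$
(1-W'')\theta(A')=i\int_\R\int_0^\infty\mathcal E(t)T_1(s)\mathcal E(t+s)^*\,dt\,ds+\int_\R T_2(s)\mathcal E(s)^*\,ds.
$$
We have $e_{n+1}(t+s,y)\les\la s\ra^{n+1}e_{n+1}(t,y)$. So for large $N$ the first term has norm $O(\lambda^c)$ on every $L^p$, by \eqref{eq:Eprime} and Lemma~\ref{lem:adm}. By \eqref{eq:Eprime} again, the second term maps every $L^p$ into $\la x\ra^{-N}L^2\subset L^1\cap L^2$ with norm $O(\lambda^c)$. In particular $\|(1-W'')\theta(A')\|_{2\to2}\les\lambda^c$.

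The metrics $g_\lambda$ are uniformly elliptic, so their heat kernels obey uniform Gaussian bounds, \cite{Dav}. Consequently $\theta_1(A)$ is uniformly bounded on $L^p$ and from $L^1$ to $L^p$. Since $W''\theta(A')=\theta_1(A)W''\theta(A')$, the last display shows that $W''\theta(A')$ is uniformly bounded on $L^p$.

By \eqref{eq:chain}, the operator $(W^\lambda-1)\theta(|D|)$ is $O(1)$ on every $L^p$, $1<p<\infty$, and its $L^2$ norm is bounded by a positive power of $\lambda$. Interpolation finishes the proof.
\end{proof}

\section{Lower Bounds and Rigidity}\label{sec:rigid}

In this section $H$ may be trapping unless we say otherwise. Write $\Omega_-(y,\eta)=(x(y,\eta),\xi(y,\eta))$, and let $k$ be the maximal rank of $\partial_\eta x$. By homogeneity $k\le n-1$.

\begin{lemma}\label{lem:lower}
If $W\widetilde\chi(|D|)$ is bounded from $L^p_s$ to $L^p$, $1<p<\infty$, then $s\ge k|\frac12-\frac1p|$.
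\end{lemma}

\begin{proof}
Let $\chi_0\in C_c^\infty$ equal one near a point $y$ over which the rank $k$ is attained. Repeat Lemmas~\ref{lem:egorov} and \ref{lem:error} with $B=1$ and $\psi_3\chi_0$ in place of $C_B$, but only for $t\le0$. They used the non-trapping condition only to make $\kappa_t$ locally bounded, and for $t\le0$ this always holds. At $t=0$ we obtain $W\psi_3\chi_0=\psi_2(Q)K(0)+O_\cS(1)$. By (F2) this is a Fourier integral operator of order zero, associated with $\kappa_0=\Omega_-$ and elliptic over $\{\chi_0\ne0\}$. It differs from $W\widetilde\chi(|D|)\chi_0$ by a smoothing operator. Now apply (F4).
\end{proof}

To compute $k$ we use a Lagrangian form of a classical lemma on developable submanifolds, \cite{CL}.

\begin{lemma}\label{lem:leaf}
Let $\Lambda$ be a Lagrangian submanifold of $T^*\R^d$ which is a closed subset of an open set $O$. Let $r$ be the maximal rank of its projection to $\R^d$. Through each point of rank $r$ there is an affine subspace $\mathcal A$ of the fiber, of dimension $d-r$, such that $\Lambda$ contains the component of that point in $\mathcal A\cap O$.
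\end{lemma}

\begin{proof}
Near such a point $(z_0,\zeta_0)$ the rank is constant, so $\Lambda$ projects onto an $r$-dimensional submanifold $Y$. The form $\zeta\cdot dz$ is closed on $\Lambda$ and vanishes along the fibers, so it is the pull-back of $d\phi$ for a function $\phi$ on $Y$. Thus $\Lambda$ is locally an open subset of
$$
\Lambda_0=\{(z,\zeta):z\in Y,\ \zeta|_{T_zY}=d\phi(z)\}.
$$
Let $\mathcal A$ be the fiber of $\Lambda_0$ over $z_0$. The set of points of $\mathcal A\cap O$ near which $\Lambda=\Lambda_0$ is open, and we claim it is also closed. A limit point in $\mathcal A\cap O$ lies in $\Lambda$, and by continuity $\Lambda$ and $\Lambda_0$ have the same tangent space there. So the rank there is $r$, and nearby $\Lambda$ is an open subset of a manifold $\Lambda_1$ of the same form as $\Lambda_0$. Since $\Lambda_0$ and $\Lambda_1$ agree near some point over $z_0$, they have the same $Y$ and $d\phi$ near $z_0$. This proves the claim.
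\end{proof}

\begin{lemma}\label{lem:rank}
{\rm(i)} If $k=0$, then $H$ is flat. {\rm(ii)} If $k>0$, then $k\ge n/2$. {\rm(iii)} If $H$ is non-trapping and $S\ne\mathrm{id}$, then $k=n-1$.
\end{lemma}

\begin{proof}
(i) Since $\R^n\setminus0$ is connected, $x=x(y)$. A homogeneous canonical map satisfies $\xi\cdot dx=\eta\cdot dy$, so $\eta=x'(y)^T\xi$. Hence $x'(y)$ is invertible and $h(x(y),\xi)=|x'(y)^T\xi|^{2m}$. By ellipticity $x'(y)^{-1}$ is bounded, so $y\mapsto x(y)$ is a diffeomorphism of $\R^n$ by Hadamard's theorem. Thus $H$ is flat.

(ii) Suppose that $0<k<n/2$. Apply Lemma~\ref{lem:leaf} to the twisted graph $\Lambda=\{(x,y;\xi,-\eta)\}$ of $\Omega_-$, with $d=2n$, $r=n+k$ and $O=\{\eta\ne0\}$. As $\Lambda$ is conic, $\mathcal A$ is a linear space, of dimension $n-k\ge2$. As $\Lambda$ is a graph over $(y,\eta)$, the projection of $\mathcal A$ to the $\eta$ variable is injective. So $\mathcal A\cap O=\mathcal A\setminus0$, which is connected.

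Fix $y$ over which the rank $k$ is attained. We have shown that each $\eta$ of rank $k$ lies in an $(n-k)$-dimensional subspace on whose non-zero vectors $x(y,\cdot)$ is constant. Any two such subspaces share a non-zero vector, because $2(n-k)>n$. So $x(y,\cdot)$ is constant on the non-empty open set where its rank is $k$, which contradicts $k>0$.

(iii) Write $S(y,\eta)=(z,\theta)$, and fix a unit vector $\eta$. Let $r$ be the maximal rank of $y\mapsto\theta\in\mathbb S^{n-1}$, and suppose $r\le n-2$. Apply Lemma~\ref{lem:leaf} to the closed Lagrangian $S(\R^n\times\{\eta\})$, regarding $\theta$ as the base variable. Through each point of rank $r$, it contains a whole affine plane of values of $z$ with the same $\theta$. On that plane the impact parameter of $(z,\theta)$ is unbounded. Since $S$ is continuous and commutes with $\Phi_0^t$, the impact parameter of $(y,\eta)$ is unbounded too, and \eqref{eq:Sinf} gives $\theta=\eta$. So $\theta$ is constant on the open set where its rank is $r$. This forces $r=0$ and $\theta\equiv\eta$.

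If that happens for every $\eta$, then $\partial_yz=I$ because $S$ is symplectic, and $z=y$ by \eqref{eq:Sinf}. So if $S\ne\mathrm{id}$, there is a point $(y,\eta)$ with $|\eta|=1$ at which $\partial_y\theta$ has rank $n-1$. Its kernel is spanned by $\eta$. Write $\kappa_t=(z_t,\xi_t)$ and $\omega_t=\xi_t/|\xi_t|$. From $\Omega_-\Phi_0^t=\Phi_0^t\kappa_t$ we get, for unit vectors $\eta'$,
$$
x(y+t\eta,\eta')=(z_t+t\omega_t)\big(y+t(\eta-\eta'),\eta'\big).
$$
Hence $t^{-2}\partial_\eta x(y+t\eta,\eta)\to-\partial_y\theta(y,\eta)$ on $\eta^\perp$ as $t\to+\infty$, and $k=n-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Part (ii) follows from Lemmas~\ref{lem:lower} and \ref{lem:rank}, since for $n\le3$ an integer $k\ge n/2$ is at least $n-1$. It implies the second statement of (i); for $p=1,\infty$ interpolate with $L^2$.

Now let $H$ be flat. The metric $g$ is short range and complete, so there is an isometry $G$ from $(\R^n,g)$ onto Euclidean space. Its derivative is bounded, and $\partial_i\partial_jG=\sum_l\Gamma_{ij}^l\partial_lG$. Hence $\partial^2G\in\Sigma^{-\beta-1}$. Integrate twice along rays and large circles, using $\beta>1$ and $n\ge2$. This shows that $G$ differs from a rigid motion by an element of $\Sigma^{1-\beta}$, so we may assume $G(x)-x\in\Sigma^{1-\beta}$.

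The unitary map $Ju=|\det G'|^{1/2}u\circ G$ is bounded on every $L^p$, and $J^{-1}HJ$ is short range with principal symbol $|\xi|^{2m}$. Since $(J^{-1}-1)\la D\ra^{-1}$ is compact, $W$ is $J$ times the wave operator of $J^{-1}HJ$. The second statement of Proposition~\ref{prop:high} now applies.
\end{proof}

For metrics, the case left open by Lemma~\ref{lem:rank}(iii) does not occur. We prove the following in Section~\ref{sec:lens}.

\begin{prop}\label{prop:lens}
A non-trapping short range metric with $S=\mathrm{id}$ is flat.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
By the invariance principle we may take $m=1$. Summing Proposition~\ref{prop:low} over small dyadic $\lambda$ shows that $W(1-\widetilde\chi(|D|))$ is bounded on $L^p$ for a suitable $\widetilde\chi$. With Theorem~\ref{thm:upper} this proves that $s\ge s_p$ is sufficient. Since $g$ is not flat, Proposition~\ref{prop:lens} and Lemma~\ref{lem:rank}(iii) give $k=n-1$. Lemma~\ref{lem:lower} then shows that $s\ge s_p$ is necessary.
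\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disp}]
Let $s=s_p$ and $W_s=W\la D\ra^{-s}$. Then $W_s$ is bounded on $L^p$ and $W_s^*$ on $L^{p'}$. For $m=1$, \eqref{eq:inter} gives $e^{-itH_g}P_{ac}=W_se^{it\Delta}W_s^*(1+H_g)^s$, and $(1+H_g)^s\in\Psi^{2s,0}$.

For $m\ge2$, write $e^{-itH}P_{ac}=W_s\la D\ra^{2s}e^{-itH_0}W_s^*$. At bounded frequencies use the free estimate $\|e^{-itH_0}\|_{p'\to p}\les|t|^{-\frac nm(\frac12-\frac1p)}$. At high frequencies use
$$
\big\||D|^{n(m-1)(1-\frac2p)}e^{-itH_0}\big\|_{p'\to p}\les|t|^{-n(\frac12-\frac1p)},
$$
see \cite[Section~2]{EGG}, and note that $2s=(n-1)(1-\frac2p)\le n(m-1)(1-\frac2p)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:prop}}\label{sec:prop}

Let $X=U_0(t)xU_0(-t)=x-t\nabla q_0(D)$. A family $U_0(-t)u(t)$ is bounded in $\cS$ exactly when each $X^\alpha u(t)$ is bounded in each $H^l$. Commuting with $x$ preserves $\Psi^{1,l}$, and commuting with $\nabla q_0(D)$ maps it into $\Psi^{1,l-1}$. So for $A\in\Psi^{1,-\beta}$,
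\begin{equation}\label{eq:comm}
[X^\alpha,A]=\sum_{|\alpha'|<|\alpha|}\ \sum_{j\le|\alpha|}t^jA_{j,\alpha'}X^{\alpha'},\qquad A_{j,\alpha'}\in\Psi^{1,-\beta-j}.
\end{equation}

\emph{Proof of (i).} For $f\in\cS$ we have $X^\alpha\psi_1U_0(t)f=E(t)x^\alpha\psi_1f$. Since $E(t)$ radiates, multiplying this by $\la x\ra^{-\beta-j}$ gives $O(\la t\ra^{-\beta-j})$ in every $H^l$. The bound on $V(t)$ now follows from \eqref{eq:comm} with $A=\psi_1V$.

By \eqref{eq:M}, $M(t)=M_0(t)+i\int_0^tM(\sigma)V(\sigma)\,d\sigma$, where $M_0(t)$ is $O(1)$ on $\cS$. Iterate this $N$ times. The terms containing $M_0$ are $O(1)$ on $\cS$. Fix a seminorm; in it $M(\sigma)$ grows at most like some power $\la\sigma\ra^r$. In that seminorm the remaining term is controlled by
$$
\int_{0<\sigma_N<\dots<\sigma_1}\la\sigma_N\ra^r\prod_{j=1}^N\la\sigma_j\ra^{-\beta}\,d\sigma\les\int_0^\infty\la\sigma\ra^{r-1-N(\beta-1)}\,d\sigma,
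$$
which is finite once $N(\beta-1)>r$.

\emph{Proof of (ii).} Let $A=\Op^w(\psi_0a)\in\Psi^{0,1}$, with $a$ from \eqref{eq:escape}. All iterated commutators of $Q$ with $A$ are bounded, and $i[Q,A]-\Op(\psi_0\{q,a\})\in\Psi^{-1,-1}$. By the sharp G\aa rding inequality and \eqref{eq:calc},
\begin{equation}\label{eq:mourre}
i[Q,A]\ge\tfrac12\psi_0(Q)-\mathcal K,\qquad\mathcal K\text{ compact}.
\end{equation}
By the virial theorem, the eigenfunctions of $Q$ with eigenvalue at least $3\delta$ span a finite dimensional space. They are Schwartz functions, \cite[Section~30.2]{Hor}, so $\Theta\in\Psi^{0,0}$. As in \cite{AHS}, let $\widetilde Q$ be $Q$ with these eigenvalues moved to zero. Then $\widetilde Q-Q=O_\cS(1)$ and $U(t)\Theta=e^{-it\widetilde Q}\psi_2(\widetilde Q)$.

The operator $\widetilde Q$ satisfies \eqref{eq:mourre} and has no eigenvalues in $[3\delta,\infty)$. Since $\mathcal K$ is compact, $i[\widetilde Q,A]\ge\frac14$ on the spectral subspace of every interval in $[4\delta,\infty)$ of some fixed length. By \cite[Theorem~4.2]{JMP}, for smooth $\theta$ supported in such an interval,
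$$
\|\la A\ra^{-N}e^{-it\widetilde Q}\theta(\widetilde Q)\la A\ra^{-N}\|_{2\to2}\les\la t\ra^{1-N}.
$$
The constant depends only on the commutator bounds and on finitely many derivatives of $\theta$, not on the position of the interval. So we may sum over a partition of $\lambda^{-2}\psi_2(\lambda)$. Since $\la A\ra^N\la x\ra^{-N}$ is bounded and $Q$ is elliptic, this gives \eqref{eq:locdec}.

Let $u=U(t)\Theta f$ with $f\in\cS$. We show by induction on $|\alpha|$ that $X^\alpha u$ is bounded in every $H^l$. Suppose this is known for $\alpha'$. By \eqref{eq:locdec}, $\la x\ra^{-N-|\alpha'|}X^{\alpha'}u=O(\la t\ra^{|\alpha'|+1-N})$ in $H^l$. Interpolating between these two bounds with $N$ large gives
$$
\|\la x\ra^{-r}X^{\alpha'}u\|_{H^l}\les\la t\ra^{-r+\epsilon}\qquad\text{for all }r\ge0,\ \epsilon>0.
$$
Since $X$ commutes with $\partial_t+iQ_0$, we have $(\partial_t+iQ)X^\alpha u=i[V,X^\alpha]u$. By \eqref{eq:comm} the right side is $O(\la t\ra^{-\beta+\epsilon})$ in $H^l$. This is integrable, which closes the induction. Thus $U_0(-t)U(t)\Theta$ is $O(1)$ on $\cS$.

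It follows that $\psi_0U(t)\Theta=E(t)\,U_0(-t)U(t)\Theta$ radiates. The remaining part equals $(1-\psi_0)\psi_1(Q)U(t)\Theta$, which is $O(\la t\ra^{-\infty})$ on $\cS$ by \eqref{eq:calc} and \eqref{eq:locdec}.

\emph{Proof of (iii).} For small coefficients $\{q,x\cdot\omega\}\ge\frac12$, so there is no trapping and we may take $a=x\cdot\omega$. Then $i[Q_0,A]=\psi_0$, so \eqref{eq:mourre} holds with $\|\mathcal K\|\le\frac14$. Hence there are no eigenvalues in $[3\delta,\infty)$, and all the constants above are uniform. The same strict estimate gives the limiting absorption principle with weight $\la x\ra^{-\beta/2}$, \cite{JMP}, and with it Kato smoothness. \qed

\section{Proof of Proposition~\ref{prop:lens}}\label{sec:lens}

Here $\Omega_+=\Omega_-$, so by \eqref{eq:Omega} we have $x(y,\eta)-y\in\Sigma^{1-\beta}$ for all directions $\eta$. As in \cite{GMT}, we first improve the decay of the metric and then compare volumes. No expansion at infinity is available, and both steps are done differently.

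\begin{lemma}\label{lem:gen}
For each $\eta$, the map $y\mapsto x(y,\eta)$ is a diffeomorphism of $\R^n$.
\end{lemma}

\begin{proof}
Every geodesic segment is the image under $\Omega_-$ of a straight segment of the same length. So any geodesic segment with endpoints $x_\pm$ has length $|x_+-x_-|+o(1)$ as $|x_\pm|\to\infty$. For a unit speed geodesic $\gamma$ this gives $d_g(\gamma(-T),\gamma(T))=2T+o(1)$. Hence $\gamma$ minimizes on every finite interval, and its index form $\mathbf I$ is non-negative on compactly supported fields.

Let $|\eta|=1$ and suppose that $\partial_yx(y,\eta)e=0$ with $e\ne0$. Then $J(t)=\partial_yx(y+t\eta,\eta)e$ is a bounded Jacobi field. It vanishes at $t=0$ and tends to $e$. Let $J_T=\varphi(t/T)J$ for $t>0$ and $J_T=0$ for $t\le0$. Then
$$
\mathbf I(J_T,J_T)=T^{-2}\int_0^\infty\varphi'(t/T)^2|J|_g^2\,dt\to0.
$$
For any smooth compactly supported field $Y$ and large $T$, we have $\mathbf I(J_T,Y)=-g(J'(0),Y(0))$. By the Cauchy--Schwarz inequality $J'(0)=0$, so $J=0$, a contradiction. The map is therefore a proper local diffeomorphism of $\R^n$, and hence a diffeomorphism.
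\end{proof}

Let $Y(x,\eta)$ be the inverse map, and put $u(x,\eta)=Y\cdot\eta$. From $\xi\cdot dx=\eta\cdot dy$ we get
\begin{equation}\label{eq:u}
\nabla_\eta u=Y,\qquad\nabla_xu=\xi,\qquad|\nabla_xu|_g=|\eta|.
\end{equation}
On $|\eta|=1$, the function $w=u-x\cdot\eta$ lies in $\Sigma^{1-\beta}$ together with all its $\eta$ derivatives.

\begin{lemma}\label{lem:boot}
If $2\beta<n$, there is a diffeomorphism in $\mathrm{id}+\Sigma^{1-\beta}$ which transforms $g$ into a metric in $I+\Sigma^{-2\beta}$.
\end{lemma}

\begin{proof}
We use the following fact. If $0<a<n$ and $a+j>0$, a Fourier multiplier which is smooth away from zero and homogeneous of degree $j$ maps $\Sigma^{-a}$ into $\Sigma^{-a-j}$. To see this at a point $x$, split the input at $|z|\approx|x|/4$. Let derivatives fall on the convolution kernel for the inner part and on the input for the outer part.

Let $\gamma=g^{-1}-I$. The last equation in \eqref{eq:u} says that $\gamma(\eta,\eta)+2\eta\cdot\nabla_xw=2e$, where $e(x,\eta)\in\Sigma^{-2\beta}$. Differentiate twice in $\eta$. Writing $\eta$ derivatives of $w$ and $e$ as subscripts, we get
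\begin{equation}\label{eq:lin}
\gamma_{ij}+\partial_iw_j+\partial_jw_i+\eta\cdot\nabla_xw_{ij}=e_{ij}.
\end{equation}
Define
$$
(\mathcal B\gamma)_j=\sum_i\partial_i\gamma_{ij}-\tfrac12\partial_j\operatorname{tr}\gamma,\qquad(\mathcal L\gamma)_{ij}=\Delta\gamma_{ij}-\partial_i(\mathcal B\gamma)_j-\partial_j(\mathcal B\gamma)_i.
$$
The operator $\mathcal L$ is a multiple of the linearized Ricci operator, and it annihilates $\partial_iw_j+\partial_jw_i$. Apply it to \eqref{eq:lin} and integrate along the line $x+t\eta$, which removes the term containing $\eta\cdot\nabla_x$. Then average over $\eta\in\mathbb S^{n-1}$. The result is
$$
c_n|D|^{-1}\mathcal L\gamma=\mathcal LG,\qquad G_{ij}(x)=\int_{\mathbb S^{n-1}}\int_\R e_{ij}(x+t\eta,\eta)\,dt\,d\eta,
$$
with $c_n>0$. In the variable $z=x+t\eta$, the integral defining $G$ has a kernel homogeneous of degree $1-n$ in $x-z$. So the splitting described above gives $G\in\Sigma^{1-2\beta}$.

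Put $\mathbf v=\Delta^{-1}\mathcal B\gamma\in\Sigma^{1-\beta}$ and $\gamma'_{ij}=\gamma_{ij}-\partial_i\mathbf v_j-\partial_j\mathbf v_i$. Then $\Delta\gamma'=\mathcal L\gamma=c_n^{-1}|D|\mathcal LG$. By Liouville's theorem, $\gamma'=-c_n^{-1}|D|^{-1}\mathcal LG$. This is a multiplier of degree one applied to $G$, so $\gamma'\in\Sigma^{-2\beta}$. For large $R$, the map $x\mapsto x-(1-\varphi(|x|/R))\mathbf v(x)$ is a diffeomorphism. In the new coordinates the inverse metric is $I+\gamma'$ modulo $\Sigma^{-2\beta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lens}]
The change of variables in Lemma~\ref{lem:boot} does not alter the asymptotes of any geodesic, so it preserves the hypothesis $S=\mathrm{id}$. We apply it finitely many times, decreasing $\beta$ slightly if $2\beta=n$. We may thus assume that $2\beta>n$.

Let $d\eta$ be normalized measure on $\mathbb S^{n-1}$. For fixed $x$, the homogeneous map $\eta\mapsto\nabla_xu$ is a bijection from the Euclidean unit ball onto $\{|\xi|_g\le1\}$, by Lemma~\ref{lem:gen} and since $\Omega_-$ is bijective. Its Jacobian is $\det\partial_xY>0$. Comparing volumes, we get
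\begin{equation}\label{eq:vol}
\sqrt{\det g(x)}=\int_{\mathbb S^{n-1}}\det\partial_xY(x,\eta)\,d\eta.
\end{equation}
Next we use the averaging map of Burago and Ivanov, \cite{BI},
$$
\overline Y(x)=\int_{\mathbb S^{n-1}}Y(x,\eta)\,d\eta=n\int_{\mathbb S^{n-1}}u(x,\eta)\,\eta\,d\eta.
$$
The second equality is the divergence theorem in $\eta$. The derivative $\partial_x\overline Y=n\int\eta\otimes\nabla_xu\,d\eta$ is $n$ times an average of rank one maps of norm one from $(T_x\R^n,g)$ to Euclidean space. So its singular values sum to at most $n$. By the inequality of the means,
$$
\mathcal D(x):=\sqrt{\det g(x)}-\det\partial_x\overline Y(x)\ge0,
$$
with equality only if $\partial_x\overline Y(x)$ is an isometry.

For a vector field $\mathbf z\in\Sigma^{1-\beta}$, the expression $\det(I+\partial\mathbf z)-1-\operatorname{div}\mathbf z$ is a sum of minors of order at least two. It is therefore the divergence of a field of size $O(\la x\ra^{1-2\beta})$. Apply this to $Y(\cdot,\eta)-x$ in \eqref{eq:vol}, and to its average $\overline Y-x$. The constant and linear terms cancel, and
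$$
\int_{|x|<R}\mathcal D(x)\,dx=O(R^{n-2\beta})\to0\qquad\text{as }R\to\infty.
$$
Hence $\mathcal D=0$. So $\overline Y$ is a local isometry, and $g$ is flat.
\end{proof}

\end{document}
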